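\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem*{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\Flb}{\overline{\mathbb{F}}_\ell}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\gH}{\overline{\mathrm{H}}{}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title[Kolyvagin derivatives and mod $\ell$ cohomology]{Kolyvagin derivatives of zeta functions and mod $\ell$ \'etale cohomology in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

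\begin{abstract}
Let $X$ be a smooth subvariety of a fixed projective space over a finite field $\F_q$ of characteristic $p$, cut out by equations of degree at most $d$. Let $\ell\neq p$ be a prime such that the hard Lefschetz theorem holds for $X$ modulo $\ell$. We give a randomized algorithm which computes the mod $\ell$ \'etale cohomology of $X$, as a Galois module, in time polynomial in $d$, $\ell$, $p$ and $\log q$. We deduce the same for smooth complete intersections of degree prime to $\ell$, and for smooth surfaces in $\PP^3$ at every $\ell\neq p$. In arbitrary characteristic, the problem reduces in polynomial time to point counting.

The algorithm rests on a structure theorem which reads the Jordan blocks of Frobenius from the orders of vanishing of Kolyvagin derivatives of $L$-functions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
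We study the complexity of computing the Galois modules $\rH^i(X_{\overline{\F}_q},\Fl)$ from the equations of a variety $X$ over $\F_q$. Equivalently, we ask for the Jordan normal form of Frobenius on these groups.

Edixhoven and Couveignes asked for algorithms for mod $\ell$ cohomology which run in time polynomial in $\ell$ \cite[Chaps. 1 and 15]{EC}. Computability itself was stated as a hypothesis in \cite[Hyp. 7.4]{PTvL}, and was proved by Madore and Orgogozo without a bound on the running time \cite{MO}. The question of explicit bounds is raised in \cite{Jin}. We know of no earlier algorithm for $\rH^2$ of a smooth surface of degree $d$ in $\PP^3$ which is polynomial in $d$, even when $q$ and $\ell$ are fixed. The obvious difficulty is that cohomology classes are defined over fields, and trivialized by covers, whose degrees can be exponential in $d$.

In small characteristic, the zeta function can be computed in polynomial time by the work of Lauder and Wan \cite{LW}. It does not determine the Jordan blocks, as isogenous elliptic curves already show. We prove that the zeta functions of polynomially many auxiliary varieties do.

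\begin{thmintro}
Fix $N$. Let $X\subseteq\PP^N_{\F_q}$ be a smooth, geometrically connected, closed subscheme given by equations of degree at most $d$, and let $\ell\neq p$ be a prime. Assume that hard Lefschetz holds for $X$ with $\Fl$-coefficients, or that $X$ is a surface with $\rH^1(X_{\overline{\F}_q},\Fl)=0$. Then the Galois modules $\rH^i(X_{\overline{\F}_q},\Fl)$ can be computed up to isomorphism, with bounded probability of error, in time polynomial in $d$, $\ell$, $p$ and $\log q$.
\end{thmintro}

The algorithm never writes down a cohomology class. We twist the $L$-function of a Lefschetz pencil by a character of $\ell$-power order ramified at one random point of $\PP^1$, and expand the result in the group ring. The coefficients behave like generic minors of $1-T\cdot\mathrm{Frob}$. Their distribution is governed by a Galois group of exponential order. Equidistribution in this group sets in over finite fields of exponential cardinality, and $p$-adic point counting is still polynomial over such fields.

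\subsection*{Organization of this article}
The main theorems, their applications and the comparison with earlier work are in \S\ref{sec:main}. In \S\ref{sec:prelim} we construct the cyclic covers and collect facts on monodromy groups. The structure theorem is proved in \S\ref{sec:structure}. In \S\ref{sec:pencils} we relate it to the primitive cohomology of a variety. The algorithm is assembled in \S\ref{sec:algorithm}.

\section{The main theorems and their applications}\label{sec:main}
\subsection{The setting}
\subsubsection{}
We write $\rH^i$ for \'etale cohomology over $\F_q$ and $\gH^i$ for cohomology after base change to $\overline{\F}_q$. Omitted coefficients are $\Fl$. The geometric Frobenius is $F$, and $F_y$ is the geometric Frobenius at a point $y$.

Let $M$ be a finite dimensional $\Fl$-vector space with an action of $F$, and let $a\in\Flb^\times$. Denote by $M_a\subseteq M\otimes\Flb$ the generalized $a$-eigenspace. The sizes of its Jordan blocks form the \textbf{Jordan partition of $M$ at $a$}. We put
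\[
M[a]=\bigoplus_{c\in\Fl^\times}M_{ca}.
\]
This functor is exact and commutes with Tate twists. The order of a rational function of $T$ at $T=a^{-1}$ is denoted by $\ord_a$.

\subsubsection{}
Let $Y$ be a smooth projective variety of dimension $m$ with hyperplane class $\eta$. We call $(Y,a)$ a \textbf{Lefschetz pair} if
\[
\eta^j:\gH^{m-j}(Y)[a]\longrightarrow\gH^{m+j}(Y)(j)[a]
\]
is bijective for every $j\geq0$. Hard Lefschetz modulo $\ell$ is the assertion that this holds for all $a$.

\subsubsection{}
Let $U\subseteq\A^1_{\F_q}$ be a dense open subset, $j:U\to\PP^1$ the inclusion, and $\sigma$ the number of geometric points of $\PP^1\setminus U$. A \textbf{Picard--Lefschetz sheaf} is a non-zero, tame, lisse $\Fl$-sheaf $V$ on $U$ with the following properties.
\begin{itemize}
\item It has a perfect alternating pairing $V\times V\to\Fl(1-m)$ for some integer $m$.
\item Its geometric monodromy group $G$ is absolutely irreducible and is generated by transvections.
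\end{itemize}
We call $a\in\Flb^\times$ \textbf{admissible} if $a^{\ell-1}$ is not Galois conjugate to its inverse over $\Fl$. This depends only on $a\Fl^\times$, and it implies $a\notin\Fl$.

\subsubsection{}
Fix $\kappa\geq1$ and put $e=(\ell-1)\ell^\kappa$. Let $\theta\in U(\F_{q^e})$ have degree $e$ over $\F_q$, and let $v$ be the corresponding closed point. In \S\ref{subsec:covers} we construct a cyclic extension $K_\theta/\F_q(z)$ of degree $\ell^\kappa$ which is totally ramified at $v$, unramified elsewhere, and split at $\infty$. Choosing a generator $1+x$ of its Galois group, we identify the group ring over $\Fl$ with $\Lambda=\Fl[x]/(x^{\ell^\kappa})$. Let $\cL_\theta$ be the tautological $\Lambda$-sheaf of rank one on $\PP^1\setminus v$. For a constructible $\Fl$-sheaf $\mathcal G$ on $\PP^1$, put
\[
L_\theta(\mathcal G,T)=\prod_{y\neq v}\det\nolimits_\Lambda\bigl(1-T^{\deg y}F_y\mid(\mathcal G\otimes\cL_\theta)_{\bar y}\bigr)^{-1}.
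\]
The \textbf{Kolyvagin derivatives} of $V$ at $\theta$ are the coefficients in
\[
L_\theta(j_*V,T)=\sum_{0\leq i<\ell^\kappa}\delta_\theta^{(i)}(T)\,x^i .
\]
We will see that they lie in $\Fl[T]$.

\subsection{The main theorems}
\subsubsection{The structure theorem}
\begin{thm}[Main Theorem I]\label{thm:structure}
Let $V$ be a Picard--Lefschetz sheaf of rank $r$, let $a$ be admissible, and put $\F=\Fl(a)$. Let $\lambda_1\geq\dots\geq\lambda_s$ be the Jordan partition of $\gH^1(\PP^1,j_*V)$ at $a$, and put $\lambda_{s+1}=0$. Assume $\ell^\kappa>s$, and let $0\leq i\leq s$.
\begin{enumerate}
\item[(Bound)] For every $\theta$, we have
\[
\ord_a\delta_\theta^{(i)}\geq\lambda_{i+1}+\dots+\lambda_s .
\]
\item[(Sharp)] If $i=0$ or $\lambda_i>\lambda_{i+1}$, then equality holds for at least
\[
\frac{q^e}{2(r+2)}-C\sigma|\F|^{(r+2s)^2}q^{e/2}
\]
values of $\theta$, where $C$ is an absolute constant.
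\end{enumerate}
\end{thm}
\begin{proof}
See \S\ref{subsec:bound} for (Bound) and \S\S\ref{subsec:leading}--\ref{subsec:heisenberg} for (Sharp).
\end{proof}
The indices in (Sharp) are the vertices of the convex polygon $i\mapsto\lambda_{i+1}+\dots+\lambda_s$. For large $q^e$, this polygon is therefore the lower convex hull of the points $(i,\min_\theta\ord_a\delta^{(i)}_\theta)$.

\subsubsection{The algorithm}
\begin{thm}[Main Theorem II]\label{thm:algorithm}
For each $N$ there is a randomized algorithm with the following properties. Its input is a smooth, geometrically connected, closed subscheme $X\subseteq\PP^N_{\F_q}$, given by linearly independent forms of degree at most $d$, and a prime $\ell\neq p$. Its output is a list of Jordan blocks for each $\gH^i(X)$.
\begin{enumerate}
\item With probability at least $2/3$, the output is correct at every $\alpha\in\Flb^\times$ for which $(X,\alpha)$ is a Lefschetz pair.
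\item The running time is polynomial in $d$, $\ell$, $p$ and $\log q$.
\item Given an oracle which counts points on affine hypersurfaces over finite fields, in a number of variables depending only on $N$, the running time is polynomial in $d$, $\ell$ and $\log q$.
\end{enumerate}
\end{thm}
\begin{proof}
See \S\ref{sec:algorithm}.
\end{proof}

\subsection{Applications}
In this subsection, ``computable'' means computable with the error probability and the running time of Theorem \ref{thm:algorithm}.

\subsubsection{Complete intersections}
\begin{cor}
Let $X$ be a smooth complete intersection of dimension $n\geq1$. If $\ell\nmid\deg X$, then the Galois module $\gH^n(X)$ is computable. For every $\ell\neq p$, its Jordan partitions at all $\alpha\notin\Fl$ are computable.
\end{cor}
\begin{proof}
For $1\leq j\leq n$, the groups $\gH^{n\pm j}(X)$ vanish if $n-j$ is odd. Otherwise they are Tate twists of $\Fl$, and $\eta^j$ is multiplication by $\deg X$ in suitable bases.
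\end{proof}

\subsubsection{Surfaces and their Brauer groups}
\begin{cor}\label{cor:surfaces}
Let $X$ be a surface with $\gH^1(X)=0$, for example a smooth surface in $\PP^3$. Then the Galois module $\gH^2(X)$ is computable, with no condition on $\deg X$. In particular, so is
\[
\operatorname{rank}\operatorname{Pic}(X)+\dim_{\Fl}\operatorname{Br}(X)[\ell].
\]
\end{cor}
\begin{proof}
See \S\ref{subsec:surfaces}.
\end{proof}
The Tate conjecture is not used. Whenever the Picard number of $X$ is known, we obtain the $\ell$-rank of its Brauer group.

\subsection{Remarks on Theorems \ref{thm:structure} and \ref{thm:algorithm}}
\subsubsection{}
For curves of fixed genus, the algorithms of Schoof and Pila \cite{Sch,Pil} work with the $\ell$-torsion points of the Jacobian. Couveignes \cite{Cou} computes the \emph{rational} $\ell$-power torsion in time polynomial in the degree of the curve, given the zeta function. Jin and Levrat \cite{Jin,Lev} give algorithms, with complexity bounds, for explicitly presented sheaves on curves. Saxena and Venkatesh \cite{SV} count points on the reductions of a fixed surface over a number field in polynomial time, by computing its mod $\ell$ cohomology. These methods construct torsion points or covers. In Theorem \ref{thm:algorithm}, the dimension of $X$ is arbitrary and its degree is part of the input.

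\subsubsection{}
The principle that minimal valuations of derivatives at auxiliary primes give the elementary divisors of a Selmer group is due to Kolyvagin and Mazur--Rubin \cite{Kol,MR}. Its version for modular symbols is due to Kurihara and Kim \cite{Kur,Kim}. Theorem \ref{thm:structure} is a statement of this kind. Its proof uses no Euler system. It uses instead a height pairing of Mazur--Tate type \cite{MT}, described through mixed extensions as in \cite{Nek}.

Isolating the constant part of the cohomology by comparing random fibres is the idea of Deligne's gcd theorem \cite[\S4.5]{WeilII}. It was used modulo $\ell$ by Gabber \cite{Gab} and made effective in \cite{RSV,KV}. Those results concern characteristic polynomials and torsion, rather than Jordan blocks. Lemma \ref{lem:curve} follows the method of Chavdarov \cite{Cha}.

\subsubsection{}
For a given $X$, hard Lefschetz holds modulo all but finitely many primes \cite{Gab}. We do not treat the remaining primes, beyond what is stated above, nor the coefficients $\mathbb Z/\ell^k$. The output is an isomorphism class, and no cocycles are produced. Since point counting is an ingredient, we obtain nothing new about point counting in large characteristic.

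\section{Cyclic covers and monodromy groups}\label{sec:prelim}
\subsection{The fields $K_\theta$}\label{subsec:covers}
Since $q^{\ell-1}\equiv1\pmod\ell$, we have
\begin{equation}\label{eqn:divisibility}
\ell^\kappa\mid(q^e-1)/(q-1).
\end{equation}
For $i\in\mathbb Z/e$, choose $0<e_i<\ell^\kappa$ with $e_iq^i\equiv1\pmod{\ell^\kappa}$, and put
\[
\Phi=\prod_i(z-\theta^{q^i})^{e_i}.
\]
By \eqref{eqn:divisibility}, $\ell^\kappa$ divides $\deg\Phi$. Let $y\in\F_{q^e}((1/z))$ be the $\ell^\kappa$-th root of $\Phi$ with leading coefficient $1$. Let $\varphi$ raise coefficients to the $q$-th power, and let $q_0$ be the least positive residue of $q$ modulo $\ell^\kappa$. Since $e_{i-1}\equiv q_0e_i$, we have $\varphi(y)=y^{q_0}\Psi$ for an explicit $\Psi\in\F_{q^e}(z)$. Hence $\F_{q^e}(z,y)$ is abelian over $\F_q(z)$, with group $\mu_{\ell^\kappa}\times\langle\varphi\rangle$. We let $K_\theta$ be the fixed field of $\varphi$. It lies in $\F_q((1/z))$ and has the required ramification.

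By class field theory, the Artin symbol in $K_\theta$ of a monic polynomial depends only on its class modulo $v$. The monic polynomials of any given degree $\geq e$ are equidistributed among these classes. It follows that
\begin{equation}\label{eqn:trivial}
(1-T)(1-qT)L_\theta(\Fl,T)\in\Lambda[T]
\end{equation}
has degree at most $e$. Modulo $x$, this polynomial is $1-T^e$.

\subsection{The Chebotarev theorem}\label{subsec:chebotarev}
Consider a tame representation of $\pi_1(U)$ with finite image, and let $\Gamma$ be its geometric image. Let $Q$ be a power of $q$. The Frobenius elements of the points of $U(\F_Q)$ lie in a single coset of $\Gamma$. If $S$ is a subset of this coset which is stable under conjugation by $\Gamma$, then
\[
\#\{t\in U(\F_Q):F_t\in S\}=\frac{|S|}{|\Gamma|}\,Q+O\bigl(\sigma|\Gamma|Q^{1/2}\bigr)
\]
with an absolute implied constant. This is the Weil bound for the twists of the corresponding cover, whose genus is at most $\sigma|\Gamma|$ by tameness.

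\subsection{Groups generated by transvections}
Let $V$ be a Picard--Lefschetz sheaf of rank $r$.

\begin{lem}\label{lem:groups}
Either $G=\Sp(V)$, or $\ell=2$ and $G$ is the orthogonal group of a quadratic form polarizing to the given pairing, or $\ell=2$ and $G$ is a symmetric group of degree $r+1$ or $r+2$. The index of $G$ in the image of $\pi_1(U)$ divides $\ell-1$.
\end{lem}
\begin{proof}
The list is McLaughlin's classification of the irreducible subgroups of $\Sp(V)$ generated by transvections over a prime field \cite{McL1,McL2}. If $G=\Sp(V)$, the quotient by $G$ embeds in $\Fl^\times$ through the multiplier. In the other cases $G$ is its own normalizer in $\Sp(V)$. Indeed, the invariant quadratic form is unique by irreducibility. A symmetric group has trivial centralizer, and it has only inner automorphisms unless it is $S_6=\Sp_4(\F_2)$.
\end{proof}

\begin{lem}\label{lem:count}
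Assume that $G$ is symplectic or orthogonal. Let $\gamma$ be uniformly distributed in a coset of $G$ in the image of $\pi_1(U)$, with multiplier $\varepsilon$. Let $w\in\Flb^\times$ be an element which is not conjugate to $\varepsilon/w$, and put $k=\Fl(w)$. Then the mean value of
\[
|k|^{\dim_k\ker(\gamma-w\mid V\otimes k)}-1
\]
is at most $1$. It equals $1$ if $G=\Sp(V)$ and $2[k:\Fl]\leq r$. In particular, $w$ is an eigenvalue of $\gamma$ with probability at most $1/(|k|-1)$.
\end{lem}
\begin{proof}
The displayed quantity counts the injective $\Fl$-linear maps $\iota:k\to V$ with $\gamma\iota=\iota w$. The image of such a map is totally isotropic, because no two conjugates of $w$ have product $\varepsilon$. In the orthogonal case, the quadratic form restricts to an invariant linear form on this image, which is zero as $w\neq1$.

Let $\Omega$ be the set of injective maps with totally isotropic (respectively, totally singular) image. By Witt's theorem, $G$ is transitive on $\Omega$. So each $\iota\in\Omega$ satisfies $\gamma\iota=\iota w$ with probability $1/|\Omega|$. The mean is $1$ if $\Omega$ is non-empty, and $0$ otherwise.
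\end{proof}

\begin{lem}\label{lem:avoid}
Let $a$ be admissible.
\begin{enumerate}
\item In each coset of $G$ in the image of $\pi_1(U)$, a proportion at least $1/(r+2)$ of the elements have no eigenvalue in $a\Fl^\times$.
\item A proportion at least $1/(r+2)$ of the elements of $G$ do not have the eigenvalue $a^e$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $G$ is symplectic or orthogonal. Lemma \ref{lem:count} applies to each $w\in a\Fl^\times$, and the probabilities add up to at most $(\ell-1)/(\ell^2-1)\leq1/3$. The element $a^e$ is conjugate to $a^{\ell-1}$. So it is not conjugate to its inverse, and it generates a field with at least $4$ elements. It is therefore an eigenvalue with probability at most $1/3$.

Suppose that $\ell=2$ and $G=S_k$. In both statements we must avoid a single eigenvalue $w\neq1$. We cannot have $w^k=w^{k-1}=1$. Hence all $k$-cycles or all $(k-1)$-cycles avoid $w$, and each of these classes has density at least $1/k$.
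\end{proof}

\section{Kolyvagin derivatives and a height pairing}\label{sec:structure}
\subsection{Outline of the proof}
The twist by $\cL_\theta$ deforms the matrix of Frobenius. The inequality (Bound) holds for any deformation. Equality holds when a certain minor of the first order term is invertible. We identify the first order term with the corner of a Frobenius matrix in a three step representation of $\pi_1(U)$ which does not depend on $\theta$. Commutators show that this corner is uniformly distributed. Admissibility is what prevents the self-duality of $V$ from imposing a symmetry on it.

Throughout this section, $\cF=j_*V$ and $H=\gH^1(\PP^1,\cF)$. Let $V^a$ be the twist of $V\otimes\F$ on which $F_y$ is multiplied by $a^{-\deg y}$, and put $\cF^a=j_*V^a$. Generalized eigenspaces are taken over $\F$. We put $u=1-aT$ and $R=\F[[u]]$.

\subsection{Proof of Theorem \ref{thm:structure} I: the bound}\label{subsec:bound}
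Since $V$ has no geometric invariants or coinvariants, the groups $\gH^i(\PP^1,\cF)$ and $\gH^i_c(\PP^1\setminus v,\cF)$ vanish for $i\neq1$. The geometric cohomology with compact support of $\cF\otimes\cL_\theta$ is computed by a perfect complex of $\Lambda$-modules, whose reduction modulo $x$ is concentrated in degree $1$. Hence
\[
M=\gH^1_c(\PP^1\setminus v,\cF\otimes\cL_\theta)
\]
is free over $\Lambda$, and there is an exact sequence
\begin{equation}\label{eqn:local}
0\to\gH^0(v,V)\to M/xM\to H\to0 .
\end{equation}
The trace formula with torsion coefficients prime to $p$ \cite[Fonctions $L$ mod $\ell^n$, Thm. 2.2]{SGA45} gives
\[
L_\theta(\cF,T)=\det\nolimits_\Lambda(1-TF\mid M).
\]

Write $1-TF=A_0+xA_1+\cdots$ in a basis of $M$, with $A_k$ regarded as matrices over $R$. The coefficient of $x^i$ in the determinant is a sum of determinants in which all but at most $i$ columns come from $A_0$. It therefore lies in the $i$-th Fitting ideal of $\operatorname{coker}A_0$. By \eqref{eqn:local}, this cokernel surjects onto $\bigoplus_kR/u^{\lambda_k}$, whose $i$-th Fitting ideal is generated by $u^{\lambda_{i+1}+\dots+\lambda_s}$. This proves (Bound).

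\subsection{Proof of Theorem \ref{thm:structure} II: the leading term}\label{subsec:leading}
\subsubsection{}
Call $\theta$ \textbf{regular} if $a^e$ is not an eigenvalue of $F_\theta$ on $V$. Assume that this holds. Then $\rH^*(v,V^a)=0$ and $(M/xM)_a=H_a$. By Hensel's lemma, $M\otimes\F$ has an $F$-stable direct summand lifting $H_a$, and the determinant of $1-TF$ on the complementary summand is a unit of $R\otimes\Lambda$.

Lift a fixed basis of $H_a$ to the first summand, and write $F=F_0+xF_1+\cdots$ there. Choose invertible matrices $P_1,P_2$ over $R$, independent of $\theta$, such that
\[
P_1(1-TF_0)P_2=\operatorname{diag}(u^{\lambda_1},\dots,u^{\lambda_s},1,\dots,1).
\]
The first $s$ columns of $P_2\bmod u$ form a basis $c_1,\dots,c_s$ of $\ker(F_0-a)$. The first $s$ rows of $P_1\bmod u$ form a basis $c'_1,\dots,c'_s$ of the dual of $\operatorname{coker}(F_0-a)$. Put
\[
B_\theta=(c'_kF_1c_l)_{1\leq k,l\leq s}.
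\]

\begin{lem}\label{lem:minor}
Let $\theta$ be regular and let $i$ be as in (Sharp). Equality holds in (Bound) if and only if the upper left $i\times i$ block of $B_\theta$ is invertible. For $i=0$, the condition is empty.
\end{lem}
\begin{proof}
Expand $\det(P_1(1-TF)P_2)$ as a sum over subsets $I$ of the indices. The term for $I$ is the principal $I$-minor of $-TP_1(xF_1+\cdots)P_2$, multiplied by the diagonal entries outside $I$. Only subsets with $|I|\leq i$ contribute to the coefficient of $x^i$. Among these, $I=\{1,\dots,i\}$ is the only one for which $\sum_{k\notin I}\lambda_k$ is as small as $\lambda_{i+1}+\dots+\lambda_s$.
\end{proof}

\subsubsection{}
The Hochschild--Serre spectral sequence identifies $\ker(F_0-a)$ with $\rH^1(\PP^1,\cF^a)$ and $\operatorname{coker}(F_0-a)$ with $\rH^2(\PP^1,\cF^a)$. By Poincar\'e duality over $\F_q$, and since duality on a curve commutes with $j_*$ \cite[Dualit\'e, Thm. 1.3]{SGA45}, the $c'_k$ form a basis of
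\begin{equation}\label{eqn:dual}
\operatorname{Ext}^1(\cF^a,\F(1))=\rH^1(\PP^1,\cF^{a'}),\qquad a'=q^m/a .
\end{equation}
They define an extension
\[
0\to\F(1)^s\to\mathcal E\to\cF^a\to0 .
\]
Since $\rH^2(\A^1,\F(1))=0$, each $c_l$ lifts to a class $\tilde c_l\in\rH^1(\A^1,\mathcal E)$. These lifts define an extension of $\F^s$ by $\mathcal E$ on $\A^1$. Its restriction to $U$ is a representation
\[
\tilde\rho(\gamma)=\begin{pmatrix}\omega(\gamma)&C'(\gamma)&Z(\gamma)\\0&\rho(\gamma)&C(\gamma)\\0&0&1\end{pmatrix}\in\mathrm{GL}_{r+2s}(\F)
\]
of $\pi_1(U)$. Here $\omega$ is the mod $\ell$ cyclotomic character and $\rho$ is the action on $V^a$. This representation does not depend on $\theta$. It is tame, because wild inertia acts through a unipotent group in characteristic $\ell$. If $\omega(\gamma)=1$ and $\rho(\gamma)-1$ is invertible, put
\[
\mu(\gamma)=Z(\gamma)-C'(\gamma)(\rho(\gamma)-1)^{-1}C(\gamma).
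\]
This is the map from the top quotient to the bottom subspace induced by $\tilde\rho(\gamma)-1$ on its generalized kernel. So it is invariant under conjugation by the geometric fundamental group.

\begin{prop}\label{prop:height}
If $\theta$ is regular, then $B_\theta$ is a non-zero scalar multiple of $\mu(F_\theta)$.
\end{prop}
\begin{proof}
By regularity, $\rH^*_c(\PP^1\setminus v,\cF^a)=\rH^*(\PP^1,\cF^a)$. Consider the connecting map $\rH^1_c\to\rH^2_c$ of
\[
0\to\cF^a\xrightarrow{\ x\ }\cF^a\otimes\cL_\theta/x^2\to\cF^a\to0 .
\]
By the snake lemma for $a^{-1}F-1$ on $(M/x^2M)\otimes\F$, it is induced by $\pm a^{-1}F_1$. It is also the cup product with the class $\psi\in\rH^1(\PP^1\setminus v,\Fl)$ of the extension $\cL_\theta/x^2$. Thus, up to a common non-zero scalar, the entries of $B_\theta$ are
\[
\operatorname{tr}\bigl(\psi\cup(c'_k\circ c_l)\bigr),\qquad c'_k\circ c_l\in\rH^2_c(\PP^1\setminus v,\F(1)).
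\]
The functional $\operatorname{tr}(\psi\cup-)$ is non-zero by duality, since $\psi\neq0$. It kills the cycle class of $\infty$, since $\infty$ splits in $K_\theta$.

Let $\iota$ be the inclusion of $\A^1\setminus v$ in $\A^1$. By purity, the class of $\infty$ spans the kernel of the restriction
\[
\rH^2_c(\PP^1\setminus v,\F(1))\to\rH^2(\A^1,\iota_!\F(1)).
\]
The target sits in the exact sequence
\[
\rH^1(\A^1,\F(1))\to\rH^1(v,\F(1))\to\rH^2(\A^1,\iota_!\F(1))\to0 .
\]
The first arrow is $\F_q^\times\otimes\F\to\F_{q^e}^\times\otimes\F$, which vanishes by \eqref{eqn:divisibility}. So the target is the line $\rH^1(v,\F(1))$, and our functional is a non-zero multiple of the restriction.

It remains to compute the restriction of $(c'_k\circ c_l)_k$. It is the image of $c_l\in\rH^1(\A^1,\iota_!\cF^a)$ under the connecting map of $\iota_!\mathcal E$. Consider the nine term diagram formed by the sequence defining $\mathcal E$, its extension by zero from $\A^1\setminus v$, and its restriction to $v$. The usual chase shows that this image is, up to sign, the boundary of
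\[
\tilde c_l|_v\in\rH^1(v,\mathcal E)=\rH^1(v,\F(1)^s).
\]
Now $\rH^1(v,\mathcal E)$ is the cokernel of $F_\theta-1$, and the classes $\tilde c_l|_v$ are represented by the columns of $\binom{Z}{C}(F_\theta)$. Subtracting $(F_\theta-1)\binom{0}{(\rho(F_\theta)-1)^{-1}C(F_\theta)}$ leaves $\binom{\mu(F_\theta)}{0}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure} III: equidistribution}\label{subsec:heisenberg}
\begin{prop}\label{prop:centre}
The geometric image $\Gamma$ of $\tilde\rho$ contains every matrix which differs from the identity only in the corner $Z$.
\end{prop}
\begin{proof}
Let $\mathcal N$ be the kernel of $\rho$ in the geometric fundamental group. The map
\[
(C,C'):\mathcal N\to(V^a)^s\oplus(V^{a'})^s
\]
is a $\pi_1(U)$-equivariant homomorphism. We claim that it is surjective.

Since $G$ is absolutely irreducible, the twists of $V\otimes\Flb$ by distinct scalars are pairwise non-isomorphic. Moreover, $a'$ is not conjugate to $a$, because $a'^{\,\ell-1}=a^{1-\ell}$. Hence $V^a$ and $V^{a'}$ are non-isomorphic simple $\Fl[\pi_1(U)]$-modules with endomorphism field $\F$. If the claim fails, a non-trivial $\F$-linear combination of the $c_l$, or of the $c'_k$, therefore vanishes on $\mathcal N$.

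As $H$ injects into $\gH^1(U,V)$, this combination gives a non-zero class in $\rH^1(G,V\otimes\F)$. It is an eigenvector of $F$ with eigenvalue $a$ in the first case, and $a'$ in the second, by \eqref{eqn:dual}. By Lemma \ref{lem:groups}, $F^{\ell-1}$ lifts to an element of $\pi_1(U)$ which acts trivially on $V$. It then acts trivially on $\rH^1(G,V)$. Thus $a^{\ell-1}=1$, contrary to admissibility. The claim follows.

The commutator of $\gamma_1,\gamma_2\in\mathcal N$ differs from the identity only in its corner, which is $C'(\gamma_1)C(\gamma_2)-C'(\gamma_2)C(\gamma_1)$. By the claim, every matrix of rank one occurs. These matrices generate $\mathrm M_s(\F)$ additively.
\end{proof}

Let $\gamma$ be uniform in the coset of $\Gamma$ which contains the Frobenius elements of $U(\F_{q^e})$. Since $\ell-1$ divides $e$, we have $\omega(\gamma)=1$, and $a^e\rho(\gamma)$ is uniform in $G$. By Lemma \ref{lem:avoid}(2), $\rho(\gamma)-1$ is invertible with probability at least $1/(r+2)$. Conditionally on this, $\mu(\gamma)$ is uniform in $\mathrm M_s(\F)$ by Proposition \ref{prop:centre}. Its upper left $i\times i$ block is invertible with probability at least $\prod_{k\geq1}(1-4^{-k})>1/2$.

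Apply \S\ref{subsec:chebotarev}, with $|\Gamma|\leq|\F|^{(r+2s)^2}$, and discard the $O(q^{e/2})$ points of degree less than $e$. Lemma \ref{lem:minor} and Proposition \ref{prop:height} now give (Sharp). \qed

\section{Lefschetz pencils modulo $\ell$}\label{sec:pencils}
\subsection{Vanishing cycles}
\subsubsection{}
Let $Y$ be smooth, projective and geometrically connected, of \emph{even} dimension $m\geq2$. Put $b(Y)=\sum_i\dim\gH^i(Y)$. Take a Lefschetz pencil $(Y_t)$ over $\F_q$ of hypersurface sections of degree $D$, with $\ell\nmid D$. Let $\Delta$ be its base locus and $f:\widetilde Y\to\PP^1$ the fibration obtained by blowing up $\Delta$. Let $U\subseteq\A^1$ be the locus of smooth fibres, and put $\cH=R^{m-1}f_*\Fl|_U$.

The fibres have odd dimension. So the following facts hold in every characteristic, and with $\Fl$-coefficients; see \cite[XV, XVIII]{SGA7} and \cite[\S\S4.2--4.3]{WeilII}.
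\begin{enumerate}
\item[(a)] We have $R^{m-1}f_*\Fl=j_*\cH$. The sheaves $R^if_*\Fl$ are geometrically constant for $i\neq m-1,m$, and also for $i=m$ if the vanishing cycles are non-zero.
\item[(b)] The sheaf $\cH$ is tame. The image of inertia at a singular fibre is generated by $w\mapsto w+\langle w,\xi\rangle\xi$, where $\xi$ is the vanishing cycle. These images generate the geometric monodromy group.
\item[(c)] The vanishing cycles are conjugate up to sign under this group.
\end{enumerate}
Let $E\subseteq\cH$ be the span of the vanishing cycles, and put $V=E/(E\cap E^\perp)$.

We also recall that $\gH^k(\widetilde Y)=\gH^k(Y)\oplus\gH^{k-2}(\Delta)(-1)$. For the inclusion $i$ of a smooth fibre, the restriction and Gysin maps are
\begin{equation}\label{eqn:blowup}
i^*(w_1,w_2)=w_1|_{Y_t}\pm\mathrm{Gys}(w_2),\qquad i_*(w)=(\mathrm{Gys}(w),\pm w|_\Delta).
\end{equation}
Weak Lefschetz and Poincar\'e duality hold modulo $\ell$ and will be used freely.

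\subsubsection{}
\begin{lem}\label{lem:vanishing}
\begin{enumerate}
\item $E^\perp$ is the image of $\gH^{m-1}(Y)$.
\item If $|\chi(Y_t)|>b(Y)+1$, then $V\neq0$.
\item If $V\neq0$, then $V$ is a Picard--Lefschetz sheaf, and
\[
\sum_k(-1)^k[R^kf_*\Fl]=-[j_*V]+[W]
\]
for a virtual, geometrically constant sheaf $W$.
\item If $V\neq0$ and $(Y,a)$ is a Lefschetz pair, then
\[
\gH^1(\PP^1,j_*\cH)[a]\simeq\gH^1(\PP^1,j_*V)[a].
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) By (a) and (b), $E^\perp=\gH^0(\PP^1,R^{m-1}f_*\Fl)$. The Leray differential on this group lands in the kernel of $i_*$ on $\gH^{m-2}(Y_t)(-1)$. That kernel is zero by \eqref{eqn:blowup}, since restriction to $\Delta$ is injective. So $E^\perp$ is the image of $\gH^{m-1}(\widetilde Y)$. The summand $\gH^{m-3}(\Delta)(-1)$ adds nothing to the image, because its classes come from $Y$.

(2) If $V=0$, the vanishing cycles are pairwise orthogonal, hence fixed by monodromy. Then $\dim E\leq1$ by (c). By (1), it follows that $b(Y_t)\leq b(Y)+1$.

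(3) By (c), every $\xi$ has non-zero image in $V$. A non-zero invariant subspace of $V\otimes\Flb$ is not orthogonal to all the $\xi$. So it contains one of them by (b), and all of them by (c). Thus $V$ is a Picard--Lefschetz sheaf.

Now consider the filtration
\[
0\subseteq E\cap E^\perp\subseteq E+E^\perp\subseteq\cH .
\]
Its outer graded pieces are geometrically constant, and the middle one is the direct sum of $V$ and a geometrically constant sheaf. The inertia invariants of $\cH$ at a singular fibre are $\xi^\perp$, and $\xi^\perp+E=\cH$. Hence $j_*$ is exact on this filtration. Together with (a), this gives the formula.

(4) By (1) and duality, $E$ is the kernel of the surjective Gysin map $\cH\to\gH^{m+1}(Y)(1)$. So the outer pieces are the kernel and cokernel of
\[
D\eta:\gH^{m-1}(Y)\to\gH^{m+1}(Y)(1).
\]
Their $[a]$-parts vanish, and so do those of their cohomology on $\PP^1$. A geometrically constant sheaf on $\PP^1$ has no $\gH^1$.
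\end{proof}

\subsection{Primitive cohomology}
For a Lefschetz pair $(Y,a)$ of any dimension $m$, and $k\leq m$, let $P^k(Y)$ be the kernel of $\eta^{m-k+1}$ on $\gH^k(Y)[a]$. The Lefschetz decomposition holds on the $[a]$-part. In the free abelian group generated by the Jordan blocks, define
\[
\mathsf A(Y,a)=\sum_{k\geq0}(-1)^k\,P^{m-2k}(Y)(-k).
\]

\begin{prop}\label{prop:primitive}
Let $(Y,a)$ be a Lefschetz pair of even dimension $m\geq2$, with a pencil as above such that $V\neq0$.
\begin{enumerate}
\item $(\Delta,a)$ is a Lefschetz pair, and
\[
\gH^1(\PP^1,j_*V)[a]=\mathsf A(Y,a)+\mathsf A(\Delta,a)(-1).
\]
\item If $t\in U(\F_q)$ satisfies $V_t[a]=0$, then $(Y_t,a)$ is a Lefschetz pair and $P^k(Y_t)\simeq P^k(Y)$ for $k\leq m-1$.
\end{enumerate}
\end{prop}
\begin{proof}
We take $[a]$-parts everywhere.

(1) For $k\geq1$, restriction and Gysin isomorphisms identify $\eta^k$ on $\gH^{m-2-k}(\Delta)$ with $D^2\eta^{k+2}$ on $\gH^{m-2-k}(Y)$. So $(\Delta,a)$ is a Lefschetz pair. Let $E_\Delta$ be the kernel of the Gysin map $\gH^{m-2}(\Delta)\to\gH^{m+2}(Y)(2)$. Since $\eta^2$ is bijective on $\gH^{m-2}(Y)$, we have
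\[
\gH^m(Y)=P^m(Y)\oplus\eta\,\gH^{m-2}(Y)(-1),\qquad\gH^{m-2}(\Delta)=E_\Delta\oplus\gH^{m-2}(Y).
\]
The Gysin isomorphisms above the middle degree of $\Delta$ also give
\begin{equation}\label{eqn:delta}
P^{m-2}(\Delta)=E_\Delta\oplus P^{m-2}(Y),\qquad P^k(\Delta)=P^k(Y)\quad(k<m-2).
\end{equation}

By the Leray spectral sequence, $\gH^1(\PP^1,j_*\cH)$ is the middle homology of
\[
\gH^{m-2}(Y)(-1)\xrightarrow{\ i_*\ }\gH^m(\widetilde Y)\xrightarrow{\ i^*\ }\gH^{m+2}(Y)(1).
\]
Here the outer terms are $\gH^{m-2}(Y_t)(-1)$ and $\gH^m(Y_t)$, identified by weak Lefschetz. By \eqref{eqn:blowup}, $i^*$ kills $P^m(Y)\oplus E_\Delta(-1)$. The complementary summand consists of two copies of $\gH^{m-2}(Y)(-1)$. The map $i_*$ injects into it, and $i^*$ maps it onto the last term. Counting dimensions, it contributes no homology. By Lemma \ref{lem:vanishing}(4),
\[
\gH^1(\PP^1,j_*V)[a]\simeq P^m(Y)\oplus E_\Delta(-1).
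\]
By \eqref{eqn:delta}, the sum $\mathsf A(Y,a)+\mathsf A(\Delta,a)(-1)$ telescopes to the same class.

(2) The module $\cH_t/E^\perp$ is an extension of the cokernel of $D\eta$ by $V_t$, so its $[a]$-part vanishes. Thus restriction from $Y$ to $Y_t$ is bijective in degrees at most $m-1$. The Gysin map is bijective in degrees at least $m$. Their composite is $D\eta$, which gives both assertions.
\end{proof}

\subsection{Making an eigenvalue admissible}
The eigenvalue $q$ on $\gH^2$ of a surface, which matters for Corollary \ref{cor:surfaces}, is not admissible. We move eigenvalues by taking products with curves. Let $g>\ell$ be a prime. A smooth plane curve $C$ of genus $h$ is \textbf{$g$-separating} if $2h<3g$ and $F$ has an eigenvalue $\beta$ of degree $g$ over $\Fl$ on $\gH^1(C)$.

The group $\mathsf Q=\F_{\ell^g}^\times/\Fl^\times$ has order $1+\ell+\dots+\ell^{g-1}$, which is odd and prime to $\ell-1$. Since $g$ is odd, no non-trivial element of $\mathsf Q$ is Galois conjugate to its inverse. In particular, an element $w$ of degree $g$ is not conjugate to $q/w$. The eigenvalues $w$ and $q/w$ of a symplectic similitude with multiplier $q$ have the same multiplicity. So in dimension $2h<3g$, such a similitude has either no eigenvalue of degree $g$, or exactly $2g$ of them. In the second case they are simple, and all other eigenvalues have degree less than $g$.

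\begin{prop}\label{prop:product}
Let $Y$ be smooth and projective. Assume that $g>b(Y)$ and $g>[\Fl(a):\Fl]$, and let $C$ be $g$-separating. Then $a\beta$ is admissible. If $(Y,a)$ is a Lefschetz pair, then so is $(Y\times C,a\beta)$ for the Segre embedding, and
\[
P^{k+1}(Y\times C)\simeq P^k(Y)\otimes\beta .
\]
Here $\otimes\beta$ multiplies the action of $F$ by $\beta$.
\end{prop}
\begin{proof}
Let $k_0$ be the extension of $\Fl$ of degree $(g-1)!$. It contains $a$ and all eigenvalues on $\gH^*(Y)$, and $\mathsf Q$ injects into $\Flb^\times/k_0^\times$. The image of $(a\beta)^{\ell-1}$ there is a non-trivial element of $\mathsf Q$. Hence $a\beta$ is admissible.

The conjugates of $\beta$ are distinct in $\mathsf Q$. Indeed, if $\tau\beta=c\beta$ with $c\in\Fl^\times$, then $c^g=1$ and $c=1$. It follows that $\beta$ is the only eigenvalue on $\gH^*(C)$ which lies in $\beta k_0^\times$. By the K\"unneth formula,
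\[
\gH^{k+1}(Y\times C)[a\beta]=\gH^k(Y)[a]\otimes\gH^1(C)_\beta .
\]
The last factor is a line, and the hyperplane class of $C$ kills it. So the Segre class acts through the hyperplane class of $Y$.
\end{proof}

\begin{lem}\label{lem:curve}
Consider a Lefschetz pencil over $\F_q$ of plane curves of even degree and genus $h$, where $g\leq h<3g/2$. The number of $g$-separating fibres over $U(\F_q)$ is at least $q/(4g)-O(\sigma\ell^{4h^2}q^{1/2})$.
\end{lem}
\begin{proof}
Over $\mathbb C$, the monodromy group of plane curves of even degree is $\Sp_{2h}(\mathbb Z)$ \cite{Bea}. Our pencil lifts to the Witt vectors, and the singular values of the lift form an \'etale divisor. By specialization of tame fundamental groups \cite[XIII]{SGA1}, we get $G=\Sp_{2h}(\Fl)$.

By Lemma \ref{lem:count} and the remarks above, each of the $\ell^g-\ell$ elements of degree $g$ is an eigenvalue with probability exactly $1/(\ell^g-1)$ in the Frobenius coset. So some such eigenvalue occurs with probability
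\[
\frac{\ell^g-\ell}{2g(\ell^g-1)}\geq\frac1{4g}.
\]
Now apply \S\ref{subsec:chebotarev}.
\end{proof}

\section{The algorithm}\label{sec:algorithm}
\subsection{Sizes and point counts}
\subsubsection{}
A quantity is \textbf{small} if it is bounded by a polynomial in $d$ and $\ell$ depending only on $N$. The bound may not depend on $q$. A \textbf{small variety} is a smooth closed subscheme of a projective space whose dimension is bounded in terms of $N$, given by equations of small degree.

For a closed subscheme of a fixed affine or projective space, the sum of the $\mathbb Q_\ell$-Betti numbers with compact support is polynomially bounded in the degree and the number of its equations \cite{Kat}. So the Euler characteristic of a small variety $Y$ is small, and so is the total degree of its zeta function. If $Y'$ is a smooth hyperplane section, then
\[
b(Y)\leq|\chi(Y)|+4b(Y')
\]
by weak Lefschetz and duality. By induction, $b(Y)$ is small. For a pencil of small degree on $Y$, the number of singular fibres is $|\chi(\widetilde Y)-2\chi(Y_t)|$. Hence $\sigma$, $r$ and $\dim\gH^1(\PP^1,j_*V)\leq\sigma r$ are small too.

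\subsubsection{}
For a fixed number of variables, the points of an affine hypersurface over $\F_Q$ can be counted in time polynomial in its degree, $p$ and $\log Q$ \cite[Thm. 1]{LW}. This is the only step whose cost is not polynomial in $\log p$, so part (3) of Theorem \ref{thm:algorithm} will follow together with part (2).

A system $f_1=\dots=f_k=0$ has the same solutions over $\F_Q$ as the norm of $\sum\omega_if_i$, where $(\omega_i)$ is a basis of $\F_{Q^k}$ over $\F_Q$. Thus we can count points on locally closed sets of small degree, and compute their zeta functions.

\subsubsection{}\label{subsubsec:large}
We may assume that $q\geq2^B$ for any prescribed small $B$. To see this, let $b$ be a small upper bound for $b(X)$. There is a small prime $\nu\geq B$ which does not divide $\ell\prod_{k\leq b}(\ell^k-1)$, since this integer has a small number of prime factors. The $\nu$-th power map is bijective on the group generated by the elements of $\Flb^\times$ of degree at most $b$. It is inverted by another power map. For $\alpha$ in this group, the Jordan partition of $F^\nu$ at $\alpha^\nu$ is that of $F$ at $\alpha$, and Lefschetz pairs correspond. We therefore replace $q$ by $q^\nu$.

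Below, every Chebotarev error term, relative to the number of points, has the form $2^{\text{small}}q^{-1/2}$. We fix $B$ so that all of them are negligible. We repeat each random search a small number of times, enough to make the total probability of failure less than $1/3$. A run which exceeds its time bound is stopped.

\subsection{The subroutines}
\begin{lem}\label{lem:pencil}
Let $Y$ be a small, geometrically connected variety of even dimension $m\geq2$. We can find a Lefschetz pencil on $Y$, of small degree $D$ prime to $\ell$, with $V\neq0$.
\end{lem}
\begin{proof}
For every $D\geq2$, the pairs of forms of degree $D$ which define a Lefschetz pencil contain a dense open set \cite[XVII, 2.5]{SGA7}. Let $D$ be small. By the Jacobian and Hessian criteria, these pairs are described by a first order formula of small size and degree, with a bounded number of quantified variables. Quantifier elimination \cite{FGM} replaces it by a quantifier free formula whose polynomials have total degree $2^{\text{small}}$. So the other pairs lie in a hypersurface of degree $2^{\text{small}}$. A random pair over $\F_q$ avoids it with probability at least $1-2^{\text{small}}/q$.

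By the adjunction formula, $\chi(Y_t)$ is a polynomial of degree $m$ in $D$. It takes each value at most $m$ times. So for some small $D$ prime to $\ell$, its absolute value exceeds our bound for $b(Y)+1$. We find such a $D$ by reading $\chi(Y_t)$ from the zeta function of a random section, and apply Lemma \ref{lem:vanishing}(2).
\end{proof}

For a morphism $\pi:S\to\PP^1$, put
\[
\zeta_\theta(S,T)=\prod_{\pi(y)\neq v}(1-F_yT^{\deg y})^{-1}\in\mathbb Z[\mathrm{Gal}(K_\theta/\F_q(z))][[T]],
\]
where $y$ runs over closed points of $S$.

\begin{lem}\label{lem:zeta}
Let $S$ be $\widetilde Y$ or $Y_t\times\PP^1$, for a pencil as in Lemma \ref{lem:pencil}. If $\ell^\kappa$ is small, then $\zeta_\theta(S,T)$ can be computed to any small precision in $T$.
\end{lem}
\begin{proof}
The logarithm of $\zeta_\theta$ is $\sum_{k,\gamma}N_{k,\gamma}\,\gamma\,T^k/k$. Here $N_{k,\gamma}$ counts the points of $S(\F_{q^k})$ away from $v$ whose Frobenius is $\gamma$. The integer $\ell^\kappa N_{k,\gamma}$ is the number of $\F_{q^k}$-points, away from $v$, on the pull-back to $S$ of the twist of $K_\theta$ by $\gamma$.

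The function field of this twist is the subfield of $K_\theta\F_{q^{k\ell^\kappa}}$ fixed by one explicit automorphism. By the formulas of \S\ref{subsec:covers}, all the fields involved have small degree over $\F_q(z)$, and their structure constants have small degree in $z$. Linear algebra over $\F_q(z)$ therefore gives a plane equation of small degree for the twist. Away from $\infty$ and the zeros of its discriminant, we count points using this equation. At each of the remaining points of $\PP^1(\F_{q^k})$, which are small in number, we compute the Frobenius element from $\Phi$ and $\Psi$ and count the points of the fibre of $\pi$.
\end{proof}

\begin{prop}\label{prop:subroutine}
Let $Y$ and the pencil be as in Lemma \ref{lem:pencil}, and let $a$ be admissible of small degree over $\Fl$. We can find $t\in U(\F_q)$ with $V_t[a]=0$, and we can compute the Jordan blocks of $\gH^1(\PP^1,j_*V)[a]$.
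\end{prop}
\begin{proof}
By Lemma \ref{lem:vanishing}(3) and the trace formula, the zeta function of $Y_t$ modulo $\ell$ is the product of $\det(1-TF\mid V_t)$ and a function independent of $t$. So the sum of its orders at the elements of $a\Fl^\times$ is $\dim V_t[a]$ plus a constant. By Lemma \ref{lem:avoid}(1) and \S\ref{subsec:chebotarev}, a random $t$ has $V_t[a]=0$ with probability at least $1/(2r+4)$. We draw a small number of values of $t$ and keep one for which the sum is least.

Choose a small power $\ell^\kappa>\sigma r$. The unknown class $W$ of Lemma \ref{lem:vanishing}(3) cancels in the ratio
\[
\Theta_\theta=\frac{\zeta_\theta(Y_t\times\PP^1,T)}{\zeta_\theta(\widetilde Y,T)}\equiv\frac{L_\theta(j_*V,T)}{\prod_wL_\theta(\Fl,wT)}\pmod\ell .
\]
Here $w$ runs over the eigenvalues on $V_t$, with multiplicity. By \eqref{eqn:trivial}, the coefficient of each $x^i$ in $\Theta_\theta$ is a rational function of small degree. We recover it from the expansion given by Lemma \ref{lem:zeta}.

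Let $a_1\in a\Fl^\times$. The $e$-th roots of unity in $\Flb$ form the group $\Fl^\times$, and no $w/a_1$ belongs to it. By \eqref{eqn:trivial}, the denominator above is thus a unit in the ring $\Flb[[1-a_1T]]\otimes\Lambda$. The numbers $\lambda_{i+1}+\dots+\lambda_s$ decrease strictly for $0\leq i\leq s$. So multiplication by a unit preserves both the inequalities and the equalities in Theorem \ref{thm:structure}.

We draw a small number of random $\theta$. For each $i$, we record the least order at $a_1$ of the coefficient of $x^i$ in $\Theta_\theta$. With high probability every vertex of the polygon is attained. The first index with order zero is then $s$, and the lower convex hull gives $\lambda_1,\dots,\lambda_s$.
\end{proof}

\begin{cor}\label{cor:alternating}
If, in addition, $(Y,a)$ is a Lefschetz pair, then $\mathsf A(Y,a)$ can be computed.
\end{cor}
\begin{proof}
Use Proposition \ref{prop:primitive}(1) and induction on the dimension. The base locus is small, and it is geometrically connected unless it is finite. If it is finite, then $\mathsf A(\Delta,a)$ is the $[a]$-part of a permutation module, which is determined by the zeta function of $\Delta$.
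\end{proof}

\subsection{Proof of Theorem \ref{thm:algorithm}}
\subsubsection{}
Let $n=\dim X$, which we may assume to be positive. We first list the possible eigenvalues. Choose a random flag $X=X_n\supseteq\dots\supseteq X_0$ of linear sections. These are smooth with high probability, as in Lemma \ref{lem:pencil}. Take the reciprocal zeros and poles of their zeta functions modulo $\ell$, and close this set under inversion and multiplication by $\Fl^\times$. We obtain a small set $\mathcal S$.

By induction on $k$, every eigenvalue on $\gH^*(X_k)$ lies in $\mathcal S$. Below the middle degree this is weak Lefschetz, and above it this is duality. An eigenvalue outside $\mathcal S$ in the middle degree could not cancel in the trace formula.

\subsubsection{}
Fix $\alpha\in\mathcal S$. Starting from $(X,\alpha)$, we apply two operations to pairs $(Y,a)$.
\begin{enumerate}
\item[(Mul)] Choose a small prime $g$ larger than $\ell$, $b(Y)$, $[\Fl(a):\Fl]$ and a suitable absolute constant. The least even degree for which plane curves have genus $h\geq g$ gives $h=g+O(\sqrt g)<3g/2$. A random pencil of this degree is a Lefschetz pencil, as in Lemma \ref{lem:pencil}. By Lemma \ref{lem:curve}, we find a $g$-separating curve $C$ in it by computing zeta functions of random fibres. Replace $(Y,a)$ by $(Y\times C,a\beta)$.
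\item[(Cut)] If $\dim Y$ is even and $a$ is admissible, find $t$ as in Proposition \ref{prop:subroutine}, and replace $(Y,a)$ by $(Y_t,a)$.
\end{enumerate}
Apply (Mul) once or twice, so as to reach a pair $(Y_n,a_n)$ of even dimension. For $k=n,\dots,1$, obtain $(Y_{k-1},a_{k-1})$ from $(Y_k,a_k)$ by applying (Cut) and then (Mul). The number of operations is bounded in terms of $N$. So every $Y_k$ is small, geometrically connected and of even dimension at least $2$, and every $a_k$ is admissible of small degree. We run the procedure of Corollary \ref{cor:alternating} on each of these pairs. All of this takes the time claimed.

\subsubsection{}
Assume that $(X,\alpha)$ is a Lefschetz pair. By Propositions \ref{prop:product} and \ref{prop:primitive}(2), every $(Y_k,a_k)$ is a Lefschetz pair, and
\[
\mathsf A(Y_k,a_k)=\mathsf A_k\otimes(a_k/\alpha),\qquad\text{where }\mathsf A_k=\sum_{i\geq0}(-1)^iP^{k-2i}(X)(-i).
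\]
Thus we know $\mathsf A_k$ for $0\leq k\leq n$. Putting $\mathsf A_k=0$ for $k<0$, we recover
\begin{gather*}
P^k(X)=\mathsf A_k+\mathsf A_{k-2}(-1),\\
\gH^k(X)[\alpha]=\bigoplus_{i\geq0}P^{k-2i}(X)(-i),\qquad\gH^{2n-k}(X)[\alpha]=\gH^k(X)(k-n)[\alpha].
\end{gather*}
These are the required Jordan blocks. Finally we undo the extension of the base field as in \S\ref{subsubsec:large}. \qed

\subsection{Proof of Corollary \ref{cor:surfaces}}\label{subsec:surfaces}
Since $\gH^1(X)=\gH^3(X)=0$, hard Lefschetz holds modulo $\ell$ if and only if $\ell\nmid\deg X$. Suppose that $\ell\mid\deg X$, and enlarge $q$ as in \S\ref{subsubsec:large}. By the Lang--Weil estimate, a random linear section of codimension two is finite and contains a rational point with probability at least $1/(2\deg X)$. Solving these zero dimensional systems in a bounded number of variables, we find a rational point of $X$. Move it to $(1:0:\dots:0)$.

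Write each equation of $X$ as $\sum_{i\geq1}x_if_i$. The blow-up $X'$ of $X$ at this point is cut out in $\PP^N\times\PP^{N-1}$ by the forms $\sum y_if_i$ and $x_iy_k-x_ky_i$. So $X'$ is small. Its degree in the Segre embedding is $4\deg X-1$, which is prime to $\ell$. Theorem \ref{thm:algorithm} computes $\gH^2(X')=\gH^2(X)\oplus\Fl(-1)$, and hence $\gH^2(X)$.

Finally, $\gH^1(X)=0$ implies that $\operatorname{Pic}(X)$ has no $\ell$-torsion and that $\rH^2(X,\mu_\ell)$ is the space of $F$-invariants in $\gH^2(X)(1)$. By the Kummer sequence
\[
0\to\operatorname{Pic}(X)/\ell\to\rH^2(X,\mu_\ell)\to\operatorname{Br}(X)[\ell]\to0,
\]
the integer in the corollary is the number of Jordan blocks of $\gH^2(X)$ with eigenvalue $q$. \qed

\end{document}
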